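\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\BB{\mathbb{B}}
\def\one{\mathbf{1}}
\def\lra{\leftrightarrow}
\def\cG{\mathcal{G}}
\def\cC{\mathcal{C}}
\def\cV{\mathcal{V}}
\def\Ann{\mathsf{Ann}}
\def\Cross{\mathsf{Cross}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Critical behavior of the vacant set of random interlacements\\ under small long-range quenched noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The vacant set of random interlacements on $\Z^d$, $d\geq3$, has a sharp phase transition, whose threshold is stable under small independent noise. Its behavior at the threshold is not understood. For percolation with quenched disorder whose correlations decay slowly, as $|x|^{-a}$, Weinrib and Halperin predicted a continuous transition with correlation length exponent $\nu=2/a$.

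We prove this prediction, in every dimension $d\geq 3$ and for all small $a$, for the vacant set perturbed by an explicit stationary noise of arbitrarily small strength. At the critical level there is no infinite component, the one-arm probability decays polynomially, and boxes are crossed with probability bounded away from $0$ and $1$ on all scales. The correlation length is comparable to $|u-u_c|^{-2/a}$ on both sides of the threshold, and Kesten's scaling relation for the percolation probability holds. The proof is a non-perturbative renormalization. As a byproduct, we couple random interlacements with a finite range model using only a polynomially small sprinkling.
\end{abstract}

\section{Introduction}

Sznitman \cite{Sz10} constructed the random interlacement $\mathcal I^u\subset\Z^d$, $d\geq3$, as the trace of a Poisson cloud of doubly infinite random walks of intensity $u$. Its complement $\cV^u$, the vacant set, percolates below a critical level $u_*\in(0,\infty)$ and not above it \cite{Sz10,SS09}. R\'ath and Sapozhnikov \cite{RS} asked what small quenched noise does to this transition. For independent noise they confined the limiting threshold to an interval $[\overline u,u_{**}]$ around $u_*$, and conjectured that the interval is a point. This is now known, by the work of Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST} and of Goswami, Rodriguez and Shulzhenko \cite{GRS}.

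These results locate the threshold, but do not describe what happens there. That is the subject of the physics papers \cite{WH,W} which motivated \cite{RS}. They predict that disorder with correlations $|x|^{-a}$, however weak, takes over the critical behavior if $a$ is small enough. The transition should then be continuous, with correlation length exponent
\[
\nu=2/a .
\]
The argument is that a box of side $n$ feels a random shift of the parameter of order $n^{-a/2}$, which should exceed the width of its own critical window. Arguments in the style of \cite{CCFS} turn this into a lower bound on $\nu$. An upper bound, or continuity, requires control of the near-critical regime on all scales.

In the plane such control comes from duality and Russo--Seymour--Welsh theory, see e.g.\ \cite{MRV}. For $d\geq3$, the closest earlier result is that of Drewitz, Pr\'evost and Rodriguez \cite{DPR}, who obtained the Weinrib--Halperin exponent for the Gaussian free field on cable systems in low dimensions. Their proof rests on exact identities which are particular to that model. For Bernoulli percolation, continuity was established only recently, through a connection inequality conjectured by Kozma and Nitzan \cite{KN}; see \cite{BR,Go} for the proof and its history. That inequality is not available for interlacements, and it does not identify any exponent.

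In this paper we prove the prediction for the vacant set with a long-range noise, in all dimensions $d\geq3$. We also prove a box-crossing property at criticality. We know of no earlier proof of the exponent $2/a$ in dimension three or more which does not use exact solvability. The noise is of a particular form, and the result does not cover the unperturbed vacant set; see Remark~\ref{rem:limits}.

\subsection{The model}

For finite $K\subset\Z^d$, let $e_K$ be the equilibrium measure of $K$ and $\mathrm{cap}(K)$ its mass. The set $\mathcal I^u\cap K$ is the trace on $K$ of a Poisson$(u\,\mathrm{cap}(K))$ number of independent simple random walks, started from $e_K/\mathrm{cap}(K)$. All levels are coupled as in \cite{Sz10}, so that disjoint intervals of levels contribute independent interlacements. Let
\[
U_x=\inf\{u:~x\in\mathcal I^u\},\qquad\text{so that}\qquad \cV^u=\{x:~U_x>u\}.
\]

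The noise depends on integers $T,s\geq2$ and on $a,\sigma,\tau>0$. Put
\[
\vartheta=T^{-a/2},\qquad \sigma_0=\tau,\qquad s_k=sT^{k-1},\qquad \sigma_k=\sigma\vartheta^{k-1}\qquad(k\geq1).
\]
Let $\psi_0(x)$, $x\in\Z^d$, be exponential variables of mean one. Let $g_{k,y}$, $k\geq1$, $y\in\Z^d$, be Gamma variables of shape $s_k^{-d}$ and scale one. All these are independent of each other and of $U$. Define
\[
\psi_k(x)=\sum_{y:\,|y-x|_\infty\leq s_k}g_{k,y}\quad(k\geq1),\qquad \Psi=\sum_{k\geq0}\sigma_k\psi_k .
\]
The field $\Psi$ is stationary and mixing, and its mean is at most $\tau+C\sigma$. The covariance of $\psi_k$ is of order one up to distance $s_k$ and vanishes beyond $2s_k$. Hence
\[
\mathrm{cov}[\Psi(0),\Psi(x)]\asymp\sigma^2(1+|x|_\infty/s)^{-a},\qquad x\neq0 .
\]
We let the noise shift the local level of the interlacement. The \emph{perturbed vacant set} is
\[
\cV^{u,\Psi}=\{x:~X_x\geq u\},\qquad\text{where}\quad X=U+\Psi .
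\]

\section{Main results}

We assume throughout that $d\geq3$ and
\begin{equation}\label{eq:param}
T\geq T_0(d),\quad 0<a\leq\frac{2}{\log_2T},\quad 0<\sigma\leq1,\quad 0<\tau\leq\tau_0(d,\sigma),\quad s\geq s_0(d,T,a,\sigma,\tau).
\end{equation}
The assertion is that $T_0,\tau_0,s_0$ can be chosen so that the theorems below hold. Every small $a$ is allowed, and the noise can be arbitrarily weak.

Write $B(n)=[-n,n]^d\cap\Z^d$. Let $\theta(u)$ be the probability that $0$ is in an infinite component of $\cV^{u,\Psi}$, and $u_c=\inf\{u:\theta(u)=0\}$. Let $\pi(n)$ be the probability that $\cV^{u_c,\Psi}$ connects $0$ to the boundary of $B(n)$.

\begin{theorem}\label{thm:cont}
Assume \eqref{eq:param}. Then $u_*<u_c\leq u_*+C(d,T,a)\sigma$, and
\[
\theta(u_c)=0 .
\]
Moreover, there are $c,C\in(0,\infty)$ such that $cn^{-d}\leq\pi(n)\leq Cn^{-c}$ for all $n\geq 1$, and
\begin{equation}\label{eq:kesten}
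\theta(u)\asymp\pi\big(\lfloor(u_c-u)^{-2/a}\rfloor\big)\qquad\text{as }u\uparrow u_c .
\end{equation}
\end{theorem}

Relation \eqref{eq:kesten} is the analogue of Kesten's planar scaling relation \cite{Ke}. It shows that $\theta$ vanishes at $u_c$ at a rate between two powers of $u_c-u$.

Our second theorem identifies the critical window. Let $\Cross_n(u)$ be the event that $\cV^{u,\Psi}$ crosses the box $[0,3n]\times[0,n]^{d-1}$ in its long direction. Let $\Ann_n(u)$ be the event that it connects $B(n)$ to $B(2n)^c$. Note that $\Cross_n(u)\subset\Ann_n(u)$. For $\lambda\in\mathbb R$, put
\[
p^-(\lambda)=\liminf_{n\to\infty}\P[\Cross_n(u_c+\lambda n^{-a/2})],\qquad p^+(\lambda)=\limsup_{n\to\infty}\P[\Ann_n(u_c+\lambda n^{-a/2})].
\]
The correlation length at level $u$ is
\[
\xi_\eps(u)=\sup\{n:~\P[\Cross_n(u)]\leq1-\eps\text{ and }\P[\Ann_n(u)]\geq\eps\}.
\]

\begin{theorem}\label{thm:nu}
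Assume \eqref{eq:param}. Then $0<p^-(\lambda)\leq p^+(\lambda)<1$ for all $\lambda$, and
\[
\lim_{\lambda\to-\infty}p^-(\lambda)=1,\qquad\lim_{\lambda\to+\infty}p^+(\lambda)=0 .
\]
Consequently, for every small enough $\eps>0$,
\[
\xi_\eps(u)\asymp|u-u_c|^{-2/a}\qquad\text{as $u\to u_c$, from either side.}
\]
\end{theorem}

The case $\lambda=0$ is the box-crossing property at criticality.

\begin{remark}\label{rem:limits}
We do not prove that $\cV^{u_*}$ itself has no infinite component, and we do not reach the full predicted range of $a$. We also use two features of the noise beyond its covariance: its scales are separated by a large fixed ratio $T$, and its layers are non-negative with exponential tails. We conjecture that both theorems hold for every Gaussian noise with covariance comparable to $|x|^{-a}$, when $a$ is small.
\end{remark}

\begin{remark}
The field $U\geq0$ enters the proofs only through stationarity, positive association, Theorem~\ref{thm:known} and Proposition~\ref{prop:fr}. These are classical or trivial when the $U_x$ are independent and uniform on $[0,1]$. So both theorems also hold for Bernoulli site percolation with correlated disorder, the setting of \cite{W}.
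\end{remark}

The proof is by induction on the layers of the noise. We show that, before the $k$th layer is added, the transition seen on scale $s_k$ is confined to a window of width much smaller than $\sigma_k$. The $k$th layer widens the window to order $\sigma_k$. We must then show that it shrinks again by a large factor between scales $s_k$ and $Ts_k$, with $T$ independent of $k$.

For this we need a sharpness theorem which is blind to the microscopic structure of the model. We prove one for finite range models to which fully open blocks are added independently (Proposition~\ref{prop:dich}). Its central step adapts the exploration of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}.

The difficulty is that a fully open block of side $s_k$ becomes ever more expensive as $k$ grows. We replace it by a \emph{net}: a random open connected set which meets any prescribed long path with high probability. Thanks to the induction hypothesis, a net of size $s_k$ has a price which does not depend on $k$. Nets of size $s_k$ then produce nets of size $s_{k+1}$, which closes the induction.

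Section~\ref{sec:known} collects known facts. The finite range approximation of $U$ is proved in Section~\ref{sec:fr}, and the uniform sharpness statement in Section~\ref{sec:block}. Nets are introduced in Section~\ref{sec:nets}. The induction is carried out in Section~\ref{sec:ind}, and the theorems are deduced in Section~\ref{sec:proofs}.

\section{Notation and known results}\label{sec:known}

\subsection{Notation}

Distances and diameters refer to the norm $|\cdot|=|\cdot|_\infty$, and $B(x,r)=x+B(r)$. Paths and connected sets are nearest-neighbor, while $*$-paths may use all steps of norm one. We put
\[
\Psi_k=\sum_{j=0}^k\sigma_j\psi_j,\qquad X_k=U+\Psi_k .
\]
All these fields are increasing functions of $(U,\psi_0,g)$, and this family is positively associated, see \cite{Te}. We refer to this as FKG. Constants $c,C$ may change from line to line. In Sections~\ref{sec:nets} and~\ref{sec:ind} they depend only on $d$.

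\subsection{Sharpness for the vacant set}

The following is a standard consequence of the $*$-connectedness of boundaries, see \cite[Lemma~2.1]{DP} or \cite{Ti}.

\begin{lemma}\label{l:top}
Let the vertices of a cube of side at least $20\ell$ be colored good or bad. If all $*$-connected sets of bad vertices have diameter less than $\ell$, then there is a unique component of good vertices which meets every connected subset of the cube of diameter at least $5\ell$.
\end{lemma}

\begin{theorem}[\cite{RS,DGRST,GRS}]\label{thm:known}
\emph{(a)} For $u>u_*$ there is $\eps>0$ such that the union of $\cV^u$ and an independent Bernoulli set of density $\eps$ connects $0$ to distance $N$ with probability at most $Ce^{-N^c}$.

\emph{(b)} For $0<u<u_*$ there is $L_0$ such that, with probability tending to $1$ as $N\to\infty$, some connected subset of $\cV^u\cap B(4N)$ passes within distance $3L_0$ of every connected subset of $B(3N)$ of diameter at least $\sqrt N$.
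\end{theorem}

Indeed, \cite[Section~7.3]{RS} gives stretched exponential bounds for $*$-paths of bad boxes, both for $u>u_{**}$ and for $u<\overline u$; see also \cite{DRS}. The first bound gives (a), and the second gives (b) by Lemma~\ref{l:top}. Finally, $u_{**}=u_*$ by \cite{DGRST} and $\overline u=u_*$ by \cite{GRS}.

\subsection{Two general tools}

The \emph{OSSS inequality} \cite{OSSS} concerns an event $A$ in a product space and an algorithm which determines $A$. It states that $\P[A]\P[A^c]\leq\sum_i\delta_iI_i$. Here $\delta_i$ is the probability that coordinate $i$ is queried, and $I_i$ is the probability that resampling it changes $\one_A$.

\emph{Soft local times} \cite[Section~4]{PT} provide the following coupling. Let $\mu$ be a measure on a countable set, and let $w_1,w_2,\dots$ be a random sequence in which $w_n$ has conditional density $p_n$ with respect to $\mu$, given the past. Then there are a Poisson process $\Pi$ of intensity $\mu\otimes dv$, $v\geq 0$, and i.i.d.\ exponential variables $\zeta_n$ of mean one, independent of the sequence, such that the $w_n$ are the first coordinates of the points of $\Pi$ under the graph of $G=\sum_n\zeta_np_n$. In any fixed region, the expected number of points under the graph equals the expected measure of the part of the region under the graph.

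\section{Finite range approximation}\label{sec:fr}

Let $\mu$ give mass $(2d)^{-L}$ to every path $w(0),\dots,w(L)$ in $\Z^d$. Take a Poisson process of labelled paths $(w,u)$ with intensity $L^{-1}\mu\otimes du$, and let $U^L_x$ be the smallest label of a path through $x$. Comparisons between interlacements and such models go back to \cite{Bo,DGRST2}. We need a sprinkling which is a power of $L$, and obtain it by joining paths at their intersections.

\begin{proposition}\label{prop:fr}
Let $\bar v<\infty$ and let $L$ be large enough. There is a coupling under which
\[
U^L\wedge\bar v\leq U\wedge\bar v+L^{-1/40}\quad\text{on }B(L^3)
\]
with probability at least $1-1/L$. The same holds with $U$ and $U^L$ interchanged.
\end{proposition}

\begin{proof}
Let $\delta=L^{-1/30}$ and $\ell=\lfloor\delta L\rfloor$. We show that, in $B(L^3)$, the set $\mathcal I^\delta$ can be coupled inside $\{U^L\leq\delta(1+3\delta)\}$, and also so as to contain $\{U^L\leq\delta(1-3\delta)\}$, with failure probability at most $L^{-2}$. Applying this independently to consecutive intervals of levels of length $\delta$ proves the proposition.

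\emph{Cutting.} Generate $\mathcal I^\delta$ by the walks started from the boundary of $B(L^4)$. The expected number of their visits to any point of $B(L^4)$ is $\delta$. Let $I$ be uniform on $\{L-\ell+1,\dots,L\}$ and $J$ uniform on $\{0,\dots,\ell-1\}$, independently. Cut each walk at the times of an independent stationary renewal process with increments $I_m-J_m$, where $(I_m,J_m)$ are copies of $(I,J)$. Place the $m$th segment on the time interval $[J_m,I_m]$, and extend it at both ends by independent steps to a path $w_m$ on $[0,L]$. The part of the walk before the first cut does not reach $B(2L^3)$.

Since $w_{m+1}(J_{m+1})=w_m(I_m)$, the paths $w_m$ form a Markov chain, with transition density
\[
p(w,w')=\ell^{-2}n(w,w'),\qquad n(w,w')=\#\{(i,j):~L-\ell<i\leq L,~0\leq j<\ell,~w(i)=w'(j)\},
\]
with respect to $\mu$. Condition on the number of walks and on their first cut points, list all the paths in one sequence, and apply soft local times. The first paths of the chains are far from $B(L^3)$. So, for $w'$ meeting $B(L^3)$, we have $G(w')=\ell^{-2}\sum\zeta_m n(w_m,w')$, summed over all paths of all chains. A given time is a cut time with probability $1/(L-\ell+1)$, hence
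\[
\E\,G(w')=\beta:=\delta/(L-\ell+1).
\]
We claim that
\begin{equation}\label{eq:slt}
\sum_{w'\text{ meeting }B(L^3)}\mu(w')\,\E\big(|G(w')-\beta|-\delta\beta\big)^+\leq L^{-2}.
\end{equation}

\emph{Concentration.} Let $b=L^{3/4}$. Write $G=G_1+G_2$, where $G_2$ collects the terms with $n(w_m,w')>b$. The sum of $\mu(w')\E G_2(w')$ is at most the expected number of $m$ such that the $m$th cut point is in $B(2L^3)$ and $n(w_m,w_{m+1})>b$. Now $n(w_m,w_{m+1})$ is bounded by the number of intersections of two independent two-sided walks of length $L$ from a common point. The $r$th moment of that number is at most $C_rL^{r/2}$. So the contribution of $G_2$ is smaller than any power of $L$.

Next, $\ell^2G_1(w')$ is a compound Poisson sum over the chains. Let $Y=\sum_m\zeta_ma_m$ be the contribution of one chain, where $a_m\leq b$. By the heat kernel bound,
\[
\E\Big[\sum_{m'>m}a_{m'}~\Big|~w_1,\dots,w_m\Big]\leq C\ell^2\sum_{i\geq1}(iL)^{-d/2}\leq b .
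\]
Therefore
\[
\E Y^r=r!\,\E\sum_{m_1\leq\dots\leq m_r}a_{m_1}\cdots a_{m_r}\leq r!\,(2b)^{r-1}\E Y .
\]
By Bernstein's inequality, $G_1(w')$ deviates from its mean by more than $\delta\beta$ with probability at most $2\exp(-c\delta^2\ell^2\beta/b)\leq2\exp(-cL^{1/12})$, and the tail beyond that point decays exponentially. The paths meeting $B(L^3)$ have polynomial $\mu$-mass, so \eqref{eq:slt} follows.

\emph{Conclusion.} Consider only paths meeting $B(L^3)$. By \eqref{eq:slt}, outside an event of probability $L^{-2}$, every $w_m$ is a point of $\Pi$ of height at most $\beta(1+\delta)$, and every point of height at most $\beta(1-\delta)$ is some $w_m$. The first statement gives the first inclusion, since the $w_m$ cover the walks. For the second inclusion, run the argument with paths of length $L+2\ell$. Their middle parts of length $L$ lie on the walks, and form a Poisson process of the required kind.
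\end{proof}

\section{Uniform sharpness for block models}\label{sec:block}

In this section $s\geq 1$ is arbitrary, and no constant depends on it. We identify $z\in\Z^d$ with the \emph{block} $Q_z=sz+[0,s)^d$. We write $\BB(A,r)$ for the set of blocks within distance $r$ of a block or set of blocks $A$. We put $\BB(r)=\BB(0,r)$ and $\partial\BB(r)=\{z:|z|=r\}$.

\begin{definition}
A random set $\omega\subset\Z^d$ of open sites is a \emph{block model} if it is positively associated and there are i.i.d.\ variables $V_z$ such that $(\omega-sz)\cap Q_0$ is a fixed function of $(V_{z+y})_{|y|\leq1}$.
\end{definition}

Sets of blocks at distance at least $3$ are thus independent. For sets of blocks, $A\lra A'$ means that $A\cap A'\neq\emptyset$ or that an open path meets a block of each. We write $\theta_n=\P[0\lra\partial\BB(n)]$.

To \emph{wire} a block is to open all its sites. Let $W_q$ be an independent set of blocks, each present independently with probability $q$. Wiring $W_q$ gives a new block model $\omega\cup W_q$. For all $q$ and $r$ there is $p(q,r)>0$ such that
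\begin{equation}\label{eq:cubes}
W_q\supset\bigcup_{z:\,\beta_z=1}\BB(z,r)\quad\text{for suitably coupled i.i.d.\ Bernoulli}(p(q,r))\text{ variables }\beta_z .
\end{equation}
To see this, mark each pair $(z,y)$ with $y\in\BB(z,r)$ independently with probability $q/|\BB(r)|$, and let $\beta_z=1$ if all pairs $(z,\cdot)$ are marked.

\begin{proposition}\label{prop:dich}
For all $q,c_1,\eps\in(0,1/2)$ there is $\Lambda=\Lambda(d,q,c_1,\eps)$ such that every block model with $\theta_3\leq1-c_1$ satisfies one of the following, for some $n\leq\Lambda$.
\begin{itemize}
\item[(i)] The probability that $\omega$ connects $B(ns)$ to $B(2ns)^c$ is at most $\eps$.
\item[(ii)] We have $n\geq100$, and one can choose a random component $\cC$ of the restriction of $\omega\cup W_q$ to $\BB(4n-10)$ with the following property. For $\omega$ in an event of probability at least $1-\eps$, and every connected $\gamma\subset B(3ns)$ of diameter at least $ns$,
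\[
\P[\,\cC\text{ contains a block of $W_q$ which meets }\gamma\mid\omega\,]\geq1-\eps .
\]
\end{itemize}
\end{proposition}

\subsection{From small to very small connection probabilities}

The first lemma combines the use of the OSSS inequality in \cite{DRT} with Menshikov's iteration \cite{Me}.

\begin{lemma}\label{l:osss}
For $q\in(0,1/2)$ there is $\delta_0>0$ with the following property. For all $N$ and $\eps$ there is $\Lambda$ such that, if $\theta_N\leq\delta_0$ for $\omega\cup W_q$, then (i) holds for some $n\leq\Lambda$.
\end{lemma}

\begin{proof}
Let $\theta_n(p)$ refer to $\omega\cup W_p$, where $p\in[q/2,q]$. Use as coordinates the pairs formed by $V_z$ and the wire at $z$. Exploring the components which meet $\partial\BB(i)$, with $i$ uniform in $[1,n]$, determines $A=\{0\lra\partial\BB(n)\}$. Each coordinate is queried with probability at most $CS_n/n$, where $S_n=\sum_{i=0}^n\theta_i(p)$.

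The influence of $z$ is at most twice the probability that $A$ fails but occurs once $\BB(z,1)$ is wired. Wiring these blocks one at a time, we bound this by $C(q)\sum_{y\in\BB(z,1)}\P[\text{the wire at $y$ is pivotal}]$. By Russo's formula,
\[
\theta_n(1-\theta_n)\leq C(q)\,(S_n/n)\,\theta_n' .
\]
Suppose that $\theta_{N_j}(q_j)\leq\delta_j\leq1/2$, and let $N_{j+1}=\lceil N_j/\delta_j\rceil$. For $p\leq q_j$ we have $S_{N_{j+1}}\leq3\delta_jN_{j+1}$, so $(\log\theta_{N_{j+1}})'\geq c/\delta_j$. Hence
\[
\theta_{N_{j+1}}(q_{j+1})\leq\delta_{j+1}:=\delta_j^{4d},\qquad\text{where}\quad q_{j+1}=q_j-C\delta_j\log(1/\delta_j).
\]
Start from $N_0=N$ and $q_0=q$. If $\delta_0$ is small, all $q_j$ exceed $q/2$. Since $N_{j+1}\leq N\delta_j^{-3}$, we get $N_j^d\delta_j\to0$. A union bound over starting blocks gives (i) with $n=N_j+1$, for some $j=j(q,N,\eps)$.
\end{proof}

\subsection{Disconnection has surface order cost}

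The next proof follows \cite{DERST}, including the final step, which is traced there to \cite{Hu}. The changes are the buffer zones, and the use of FKG in place of finite energy.

\begin{lemma}\label{l:surface}
For $q,c_1\in(0,1/2)$ there is $\delta>0$, and for every $r$ there are $c(r)>0$ and $m(r)$, such that the following holds. If $\theta_3\leq1-c_1$ and $\P[\BB(r)\lra\partial\BB(N)]\geq1-\delta$, then for $m(r)\leq m<\ell\leq N/3$,
\[
\P[\BB(m)\lra\partial\BB(\ell)\text{ in }\omega\cup W_{2q}]\geq1-\exp(-c(r)m^{d-1}).
\]
\end{lemma}

\begin{proof}
Let $\Delta=\BB(\ell+1)$. Wire $\partial\Delta$ and $\BB(m-1)$; it suffices to connect these two sets in $\Delta$. Let $\zeta=p(q,20)$, $\eps=\zeta/2$, and $t=\lfloor c'm^{d-1}\rfloor$, with $c'=c'(r)$ chosen below.

Fix a set of blocks $S$ with $\BB(m-1)\subset S\subset\Delta$, and let $G=\Delta\setminus\BB(S,3)$. Consider the component of $\partial\Delta$ in $\omega\cup W_q$, restricted to $G\cup\partial\Delta$. A block which it meets is a \emph{contact} if it is within distance $20$ of $S$. We first show that
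\begin{equation}\label{eq:contacts}
\P[\text{there are at least $t$ contacts}]\geq(1-\eps)^t .
\end{equation}
By \eqref{eq:cubes}, we may assume that $W_q$ contains two independent families of cubes. The \emph{link} at $z$ is $\BB(z,4)$, and is present with probability $p_1=p(q/2,4)$. The \emph{seed} at $z$ is $\BB(z,dr+10)$, and is present with probability $p_2=p(q/2,dr+10)$. We use only their parts in $G$. Choose $b$ with $(1-p_2)^b\leq\eps/2$.

We grow a set $K$ of blocks met by the component of $\partial\Delta$, starting from $K=\partial\Delta$. We work in rounds, and stop when $K$ holds $t$ contacts or a round fails. At the start of a round, $\omega$ has been inspected only in $\BB(K,1)$. Put
\[
D=G\setminus\BB(K,3),\qquad A=D\cap\BB(S,15),\qquad A'=(D\setminus A)\cap\BB(K,4).
\]
The configuration in $D$ is independent of the past, and every block of $D$ with a neighbor outside $D$ lies in $A\cup A'$. Below, connections are in $\omega$ and inside $D$.

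\emph{Finding a seed.} For $v\in D$, let $B_v^-$ and $B_v$ be the balls around $v$ of radii $dr$ and $dr+1$ in the graph $D$. Either $B_v^-$ meets $A\cup A'$, or it contains $\BB(v,r)$. In both cases $\P[B_v^-\lra A\cup A']\geq1-\delta$. By FKG, $B_v^-$ is connected to $A$, or to $A'$, with probability at least $1-\sqrt\delta$.

There are $(2m-1)^{d-1}$ lines of blocks through $\BB(m-1)$ in the first coordinate direction. If $c'=1/(b+9^{d-1})$, one of them avoids all previously tested seed centers and stays at distance more than $4$ from the contacts in $K$. Follow it from $\partial\Delta$ to its first block in $\BB(S,15)$. This block is at distance more than $4$ from $K$, so the line contains a path in $D$ from $A'$ to $A$. Two consecutive blocks of this path realize the two alternatives above. If $v$ is one of them, then
\[
\P[B_v\lra A]\geq1-\sqrt\delta\qquad\text{and}\qquad\P[B_v\lra A']\geq1-\sqrt\delta .
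\]
Test the seed at $v$. If it is absent, repeat with another line, making at most $b$ tests in the round. A seed is found with probability at least $1-\eps/2$.

\emph{Attaching the seed.} Let $H$ consist of $B_v$ and the blocks connected to it. With probability at least $1-\sqrt\delta$, the set $H$ contains a block of $A$, which will be a new contact. If some $z\in A'$ is within distance $2$ of $B_v$, then the seed contains $\BB(z,4)\subset G$, and so it is already attached to $K$.

Otherwise, put $f(R)=\P[B_v\not\lra R]$ for $R\subset A'$. Then $f(\{z\})\geq c_1$, and $f(R\cup R')\geq f(R)f(R')$ by FKG. Choose $j$ with $(1-p_1)^j\leq\eps/6$, put $\delta'=\eps/(6j)$, and define $\delta$ by $\sqrt\delta=(c_1\delta')^j$. Note that $\delta$ does not depend on $r$. A minimal set $R$ with $f(R)\leq\delta'$ has $f(R)\geq c_1\delta'$. Removing such sets one after another, we find $j$ disjoint subsets of $A'$ with $f\leq\delta'$. So, with probability at least $1-\eps/6$, the set $H$ contains $j$ blocks of $A'$. Their links have not been tested before, and any one of them, if present, attaches $H$ to $K$.

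Altogether, a round attaches $H$ and produces a new contact with conditional probability at least $1-\eps$. In that case we add $H$ to $K$. This proves \eqref{eq:contacts}.

\emph{Conclusion.} Let $\omega_1=\omega\cup W_q$. Obtain $\omega_2$ by adding the cubes $\BB(z,20)\cap\Delta$ independently with probability $\zeta$. By \eqref{eq:cubes}, $\omega_2$ is dominated by $\omega\cup W_{2q}$. Let $E$ be the event that $\omega_2$ does not connect $\BB(m-1)$ to $\partial\Delta$. Let $\mathcal S$ be the set of blocks met by the $\omega_2$-component of $\BB(m-1)$, and $\mathcal K$ the set of blocks met by the $\omega_1$-component of $\partial\Delta$. Let $E'$ be the event that $|\mathcal K\cap\BB(\mathcal S,20)|\geq t$.

The event $E\cap\{\mathcal S=S\}$ depends on $\omega_1$ only in $\BB(S,1)$. So \eqref{eq:contacts} gives $\P[E\cap E']\geq(1-\eps)^t\P[E]$. On the other hand, reveal $\omega_1$ and the added cubes which avoid $\mathcal K$. On $E$, these determine $\mathcal S$, and all cubes centered in $\mathcal K\cap\BB(\mathcal S,20)$ must be absent. Hence $\P[E\cap E']\leq(1-\zeta)^t$. Since $\eps=\zeta/2$, the lemma follows.
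\end{proof}

\subsection{Proof of Proposition~\ref{prop:dich}}

Let $\omega'=\omega\cup W_{q/5}$. Take $\delta_0$ from Lemma~\ref{l:osss} for $q/5$. Take $\delta$ from Lemma~\ref{l:surface} for $q/5$ and $c_1(1-q)^{7^d}$, so that the lemma applies to $\omega'$. For each $r$, let $n(r)$ be large enough for the estimates below. Put $r_0=0$ and $r_{i+1}=n(r_i+3)$, and fix $J$ with $(1-\delta)^J<\delta_0$.

If $\theta_{r_J}\leq\delta_0$ for $\omega'$, then (i) holds by Lemma~\ref{l:osss}. Otherwise, by independence of separated annuli,
\[
\delta_0<\prod_{i<J}\P[\BB(r_i+3)\lra\partial\BB(r_{i+1})\text{ in }\omega'] .
\]
So the hypothesis of Lemma~\ref{l:surface} holds with $r=r_i+3$ and $N=n:=n(r)$, for some $i<J$.

Let $m=\lceil(\log n)^{2/3}\rceil$ and $\ell=\lfloor\sqrt n\rfloor$, and add wires of density $2q/5$. Since $d\geq3$, we have $m^{d-1}\gg\log n$. So, with probability at least $1-\eps^2/2$, for every $x\in\BB(7n/2)$ there is an open path $\Gamma_x$ in $\BB(x,\ell)$ from $\BB(x,m)$ to $\partial\BB(x,\ell)$. By Markov's inequality, for $\omega$ in an event of probability at least $1-\eps$, this has conditional probability at least $1-\eps/2$.

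We merge these paths by the method of Benjamini and Tassion \cite{BT}. Let $I=\lceil d\log_2(8n)\rceil$ and $D_i=\BB(7n/2-i\ell)$, so that $D_I\supset\BB(3n+1)$. In each of $I$ rounds, add wires of density $q/(5I)$. Let $N_i$ be the number of components, inside $\BB(4n-10)$ and after $i$ rounds, which contain some $\Gamma_x$ with $x\in D_i$.

After $i$ rounds, suppose that the paths $\Gamma_x$, $x\in D_{i+1}$, lie in at least two components, and let $\cC'$ be one of these. Every block of $D_i$ is within distance $m$ of $\cC'$ or of another component counted by $N_i$. Each of the two possibilities holds for at least $\ell/2$ blocks. By isoperimetry in $D_i$, at least $c\sqrt\ell$ blocks are within distance $m+1$ of both. This gives $c\sqrt\ell\,m^{-d}$ disjoint paths of at most $Cm$ blocks, each joining $\cC'$ to another counted component. Since $(q/5I)^{Cm}=n^{-o(1)}$, one of these is wired in the next round, except with probability $\exp(-n^{1/5})$. By a union bound, $N_{i+1}\leq\max(1,N_i/2)$ for all $i$, and hence $N_I=1$, except with probability $\eps/4$.

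Finally, add wires of density $q/5$, complete all the wires used so far to $W_q$, and let $\cC$ be the component of $\Gamma_0$. Given $\gamma$ as in (ii), there are $cn/m$ disjoint paths of at most $Cm$ blocks from a block meeting $\gamma$ to one of the $\Gamma_x$, $x\in D_I$. One of them is wired in the last step, except with probability $\eps/4$. This proves (ii).\qed

\section{Patches and nets}\label{sec:nets}

\subsection{Patches}

A \emph{patch} is a random function $\Xi:\Z^d\to[0,\infty)$ which is independent of the interlacement and of the noise. We write $\Xi\preceq_k\Xi'$ if $\Psi_k+\Xi$ is stochastically dominated by $\Psi_k+\Xi'$. The domination persists if we add further layers of the noise, or $U$, or $U^L$. The relation is transitive. By conditioning, it can be added over independent patches, and averaged over auxiliary randomness.

For $k\geq1$, use blocks of side $s_k$, and let $\xi_z=\sum_{y\in Q_z}g_{k,y}$. These are i.i.d.\ exponential variables of mean one, independent of the ratios $g_{k,y}/\xi_z$, $y\in Q_z$. Given the ratios,
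\begin{equation}\label{eq:blocksum}
\psi_k=\sum_z\xi_z\rho_z,\qquad\text{where }\rho_z=1\text{ on }Q_z,\quad 0\leq\rho_z\leq1,\quad\rho_z=0\text{ outside }\BB(z,1).
\end{equation}

\begin{lemma}\label{l:patch}
Let $K,\eps>0$, let $A$ be a finite set of blocks of side $s_k$, and let $\beta_z$ be i.i.d.\ Bernoulli variables with parameter at most $\eps e^{-K}$.

\emph{(a)} We have $K\sigma_k\sum_{z\in A}\beta_z\one_{Q_z}\preceq_k3^d\eps\sigma_k\one_{\BB(A,1)}$. For $k=0$ and a set of sites $A$, we have $K\sigma_0\beta\one_A\preceq_0\eps\sigma_0\one_A$.

\emph{(b)} For every increasing event $E$, $\P[X+K\sigma_k\sum_{z\in A}\one_{Q_z}\in E]\leq e^{K|A|}\,\P[X\in E]$.
\end{lemma}

\begin{proof}
We have $\P[\xi_z+K\beta_z>x]\leq\min(1,(1+\eps)e^{-x})\leq\P[\xi_z+\eps>x]$. Also, the law of $\xi_z+K$ has density at most $e^K$ with respect to that of $\xi_z$. Now use \eqref{eq:blocksum}.
\end{proof}

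\subsection{Nets}

\begin{definition}
Let $\Xi$ be a patch and $n\leq N$. A function $F$ on $\Z^d$ is \emph{$(n,N,\eps)$-good} for $\Xi$ if $\Xi$ can be coupled with a connected, possibly empty, set $\cG\subset B(4N)\cap\{F+\Xi\geq0\}$ such that
\[
\P[\cG\cap\gamma\neq\emptyset]\geq1-\eps\quad\text{for every connected $\gamma\subset B(3N)$ of diameter at least $n$.}
\]
We call $\cG$ a \emph{net}. A random field $F$ \emph{has an $(n,N,\eps)$-net of cost $w$ at stage $k$} if there is a patch $\Xi\preceq_kw\one_{B(5N)}$ for which $F$ is $(n,N,\eps)$-good with probability at least $1-\eps$. When $n=N$ we write $(N,\eps)$.
\end{definition}

Being good is an increasing event, which depends only on $F$ in $B(4N)$. By translation we can speak of nets $\cG_x$ at any $x\in\Z^d$. Different nets always use independent patches, and are sampled independently given $F$.

\begin{lemma}\label{l:overlap}
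If $F$ is $(N,\eps)$-good at $x$ and at $x'$, and $|x-x'|\leq2N$, then $\cG_x$ meets $\cG_{x'}$ with probability at least $1-3\eps$.
\end{lemma}

\begin{proof}
With probability at least $1-2\eps$, the net $\cG_x$ meets two given opposite faces of $B(x',N)$. It then contains a connected subset of $B(x',3N)$ of diameter at least $N$, and $\cG_{x'}$ meets this subset with probability at least $1-\eps$.
\end{proof}

\begin{lemma}\label{l:boost}
There are $\eps_0\in(0,1/10)$ and $M_0$, depending only on $d$, such that the following holds for $M\geq M_0$ with $Mn$ an integer. Let $F$ be a stationary field whose restrictions to sets at distance more than $2n$ are independent.

\emph{(a)} If $\{F\geq0\}$ connects $B(n)$ to $B(2n)^c$ with probability at most $\eps_0$, then it has a connected subset of $B(4Mn)$ of diameter at least $\sqrt Mn$ with probability at most $e^{-M^{1/3}}$.

\emph{(b)} If $F$ has an $(n,\eps_0)$-net of cost $w$, then it has a $(\sqrt Mn,Mn,e^{-M^{1/3}})$-net of cost $11^dw$, at the same stage.
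\end{lemma}

\begin{proof}
Part (a) is the usual Peierls bound, so we prove (b). Place patches at the points $nz$, $|z|\leq7M/2+1$. Their sum has cost $11^dw$. Let $\cG_z$ be the corresponding nets, with $\cG_z=\emptyset$ if $F$ is not good at $nz$. For $|z|\leq7M/2$, call $z$ \emph{open} if $\cG_z$ meets the nets of all neighbors of $z$. Let $\ell=\lfloor\sqrt M/6\rfloor$. Define $\cG$ as the union of the $\cG_z$ over the open component given by Lemma~\ref{l:top}, or as $\emptyset$ if that lemma does not apply.

Fix a connected $\gamma\subset B(3Mn)$ of diameter at least $\sqrt Mn$. Call $z$ \emph{$\gamma$-bad} if it is not open, or if $\gamma$ meets $B(nz,n)$ but not $\cG_z$. If there is no self-avoiding $*$-path of $\ell$ $\gamma$-bad vertices, then $\cG$ meets $\gamma$, by Lemma~\ref{l:top}.

In each such $*$-path, select by a fixed rule at least $\ell/25^d$ vertices at mutual distance at least $13$. Let $b_z$ indicate that $F$ is not good at $nz$ or at one of the $2d$ neighboring points. By Lemma~\ref{l:overlap},
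\[
\P[\cG\cap\gamma=\emptyset\mid F]\leq\Sigma(F):=\sum_{*\text{-paths}}~\prod_{\text{selected }z}\big(b_z+(6d+1)\eps_0\big).
\]
The right side does not depend on $\gamma$. The selected $b_z$ are independent, so $\E\Sigma(F)\leq CM^de^{-\ell}$ if $\eps_0$ is small. Markov's inequality completes the proof.
\end{proof}

\section{The critical window contracts}\label{sec:ind}

Let $Z_k=\sum_{|z|\leq5}\xi_z$, where the $\xi_z$ belong to layer $k\geq1$. The $Z_k$ are i.i.d.\ Gamma variables of shape $11^d$, and $\psi_k\leq Z_k$ on $B(4s_k)$. We choose the following constants in turn. They depend only on $d$.
\begin{itemize}
\item $K$ is such that $\P[Z_1>K]\leq\eps_0/2$.
\item $\kappa\in(0,1)$ is such that, with probability at least $3/4$, there is an infinite path from $0$ of vertices $z$ with $\psi_k\geq4\kappa$ on $B(s_kz,4s_k)$. It exists by \eqref{eq:blocksum} and a Peierls argument.
\item $\eta=\min(u_*,\kappa/(100\cdot11^d))$, and $c_1=\P[Z_1\leq\kappa]/2$.
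\item $q\in(0,1/2)$ is so small that, for every finite set of blocks $A$ of side $s_k$,
\begin{equation}\label{eq:q}
(K+1)\sigma_k\sum_{z\in W_q\cap A}\one_{B(s_kz,5s_k)}~\preceq_k~\frac{\eta\sigma_k}{2\cdot11^d}\,\one_{\BB(A,6)} .
\end{equation}
This is possible by \eqref{eq:cubes} and Lemma~\ref{l:patch}(a), as the cubes overlap at most $11^d$ times.
\item $\Lambda=\Lambda(d,q,c_1,\eps_0/2)$ is given by Proposition~\ref{prop:dich}.
\item $T_0\geq2^{200}$ is large compared to $\Lambda$, as required below.
\end{itemize}
Put $\epsilon=T^{-2}$ and $w_k=\eta\sigma_k$. By \eqref{eq:param}, $w_{k+1}\geq w_k/2$ and $a\leq1/100$.

\begin{proposition}\label{prop:ind}
Under \eqref{eq:param}, there are levels $h_k$, $k\geq1$, with $h_1=u_*$ and
\begin{equation}\label{eq:h}
2\kappa\sigma_k\leq h_{k+1}-h_k\leq(K+1)\sigma_k ,
\end{equation}
such that the following hold for all $k\geq1$.
\begin{itemize}
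\item[$(A_k)$] With probability at least $1-\epsilon$, the set $\{X_{k-1}\geq h_k+w_k\}$ has no connected subset of $B(4s_k)$ of diameter at least $s_k$.
\item[$(B_k)$] The field $X_{k-1}-h_k$ has an $(s_k,\epsilon)$-net of cost $w_k$ at stage $k-1$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The first scale.} The set $\{X_0\geq u_*+w_1\}$ is contained in the union of $\cV^{u_*+w_1/2}$ and $\{\psi_0\geq w_1/(2\tau)\}$. So $(A_1)$ follows from Theorem~\ref{thm:known}(a), for small $\tau$ and large $s$.

For $(B_1)$, take $\Xi=(w_1/2+u_*\beta)\one_{B(4s)}$, where $\beta$ is a Bernoulli field. If its density is small, $\Xi$ has cost $w_1$, by Lemma~\ref{l:patch}(a). In $B(4s)$, the set $\{X_0+\Xi\geq u_*\}$ contains $\cV^{u_*-w_1/2}\cup\{\beta=1\}$. Let $\cG$ be its component containing the set from Theorem~\ref{thm:known}(b). A connected $\gamma\subset B(3s)$ of diameter at least $s$ is joined to that set by a number of disjoint paths of length at most $3dL_0$ which tends to infinity with $s$, uniformly in $\gamma$. With high probability $\beta=1$ on one of them. This gives $(B_1)$ for large $s$.

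\emph{Passing to finite range.} Assume $(A_k)$ and $(B_k)$, and abbreviate $L=s_k$, $h=h_k$, $w=w_k$, $w'=w_{k+1}$. Let
\[
Y'=U^L+\Psi_{k-1},\qquad Y=Y'+\sigma_k\psi_k .
\]
The level sets of $Y$ are block models for blocks of side $L$, and Lemma~\ref{l:boost} applies to $Y$ and $Y'$ on all scales $n\geq L$.

All levels which we use are below $\bar v=u_*+(K+2)/(1-\vartheta)+1$. The noise and the patches are non-negative, so truncating $U$ or $U^L$ at $\bar v$ changes none of our events. If $s$ is large, then $L^{-1/40}\leq w'/8$ and $1/L\leq\epsilon/2$ for all $k$. Thus Proposition~\ref{prop:fr} transfers monotone events between $U$ and $U^L$, at the price of $w'/8$ in the level and $\epsilon/2$ in probability. In particular:
\begin{itemize}
\item[$(A')$] $(A_k)$ holds for $\{Y'\geq h+2w\}$, with $2\epsilon$ in place of $\epsilon$;
\item[$(B')$] $Y'-(h-w)$ has an $(L,2\epsilon)$-net of cost $w$ at stage $k-1$.
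\end{itemize}

\emph{The new level.} Let $t^*$ be the infimum of all $t$ such that, for some $n\leq\Lambda$, the set $\{Y\geq t\}$ connects $B(nL)$ to $B(2nL)^c$ with probability at most $\eps_0$. Taking $n=1$ and using $(A')$, we get $t^*\leq h+2w+K\sigma_k$.

For a lower bound, condition on $\psi_k$ and suppose that the infinite path in the definition of $\kappa$ exists. Place nets from $(B')$ along it, until it leaves $\BB(2\Lambda+2)$. By Lemma~\ref{l:overlap}, their union connects $B(L)$ to $B(2\Lambda L)^c$, except with probability $C\Lambda^d\epsilon\leq1/4$. The patches have total cost $11^dw$, and $\psi_k\geq4\kappa$ wherever the nets lie. So, with probability at least $1/2$, this connection occurs in $\{Y\geq h-w-11^dw+4\kappa\sigma_k\}$. Hence $t^*\geq h+3\kappa\sigma_k$. We define
\[
h_{k+1}=t^*-w'/4 ,
\]
and \eqref{eq:h} follows.

\emph{Proof of $(A_{k+1})$.} For some $n\leq\Lambda$, the hypothesis of Lemma~\ref{l:boost}(a) holds for $Y-(t^*+w'/4)$ on scale $nL$. Apply the lemma with $M=T/n$. If $T_0$ is large, then $M\geq M_0$ and $e^{-M^{1/3}}\leq\epsilon/2$. Transferring to $X_k$ gives $(A_{k+1})$.

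\emph{Proof of $(B_{k+1})$.} Let $t=t^*-w'/8$ and $\omega=\{Y\geq t\}$. If $Z_k\leq\kappa$, then $\omega\cap B(4L)\subset\{Y'\geq h+2w\}$. So $(A')$ gives $\theta_3\leq1-c_1$. Since $t<t^*$, alternative (i) of Proposition~\ref{prop:dich} fails for all $n\leq\Lambda$. Therefore (ii) holds for some $n\leq\Lambda$, with $\eps=\eps_0/2$.

We now replace the wired blocks by nets. Let $W=W_q\cap\BB(4n-10)$. Let $\Xi_z$ be independent patches from $(B')$ at the points $Lz$, and put
\[
\Xi=\sum_{z\in W}\big(\Xi_z+(t-h+w)\one_{B(Lz,4L)}\big).
\]
Given $W$, each summand has cost at most $(K+1)\sigma_k$ in $B(Lz,5L)$. So, by \eqref{eq:q},
\[
\Xi\preceq_k11^{-d}w'\one_{B(5nL)} .
\]
Since $Y\geq Y'$, the set $\{Y+\Xi\geq t\}$ contains $\omega$ and the nets $\cG_z$, $z\in W$.

Fix $(Y,Y')$ such that $\omega$ has the property in (ii), and $Y'-(h-w)$ is good at all $Lz$ with $|z|\leq4n$. This has probability at least $1-\eps_0/2-C\Lambda^d\epsilon$. Condition also on $W$ and $\cC$. Call two wired blocks $z,z'$ of $\cC$ \emph{linked} if $|z-z'|\leq2$, or if both touch a common connected subset of $\omega\cap\cC$. Any two wired blocks of $\cC$ are joined by a chain of linked pairs.

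If $|z-z'|\leq 2$, then $\cG_z$ meets $\cG_{z'}$ except with probability $6\epsilon$, by Lemma~\ref{l:overlap}. For any other linked pair, fix a common connected subset. It has pieces of diameter at least $L$ in $B(Lz,3L)$ and in $B(Lz',3L)$, so both nets meet it, except with probability $4\epsilon$. Hence, except with probability $C\Lambda^{2d}\epsilon$, the nets of all wired blocks of $\cC$ lie in one component $\cG$ of $\{Y+\Xi\geq t\}\cap B(4nL)$. If this fails, we put $\cG=\emptyset$.

Let $\gamma\subset B(3nL)$ be connected, of diameter at least $nL$. By (ii), it meets a wired block $z$ of $\cC$, except with probability $\eps_0/2$. It then meets $\cG_z$, except with probability $2\epsilon$. For large $T_0$, this shows that $Y-t$ has an $(nL,\eps_0)$-net of cost $11^{-d}w'$ at stage $k$. By Lemma~\ref{l:boost}(b) with $M=T/n$, it has an $(s_{k+1},\epsilon/2)$-net of cost $w'$. Transferring to $X_k$, and using $t-w'/8=h_{k+1}$, we obtain $(B_{k+1})$.
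\end{proof}

\section{Proofs of Theorem~\ref{thm:cont} and Theorem~\ref{thm:nu}}\label{sec:proofs}

From now on, constants may depend on all the parameters. Let $h=\lim h_k$. By \eqref{eq:h},
\begin{equation}\label{eq:gap}
2\kappa\sigma_k\leq h-h_k\leq(K+1)\sigma_k/(1-\vartheta).
\end{equation}
We prove both theorems with $h$ in place of $u_c$, also in the definitions of $\pi$ and $p^\pm$. The proof will show that $\theta(h)=0$ and that $\theta(u)>0$ for $u<h$, so that $u_c=h$. The bounds on $u_c$ in Theorem~\ref{thm:cont} are then \eqref{eq:gap} with $k=1$.

Apply Lemma~\ref{l:boost} to $(A')$ and $(B')$, and transfer back to $X_{k-1}$. For $M_0\leq M\leq s_k$, with $\eps_{M,k}=e^{-M^{1/3}}+1/s_k$, we obtain the following.
\begin{itemize}
\item[$(A^*)$] With probability at least $1-\eps_{M,k}$, the set $\{X_{k-1}\geq h_k+3w_k\}$ has no connected subset of $B(4Ms_k)$ of diameter at least $\sqrt Ms_k$.
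\item[$(B^*)$] The field $X_{k-1}-(h_k-2w_k)$ has a $(\sqrt Ms_k,Ms_k,\eps_{M,k})$-net of cost $11^dw_k$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:nu}]
Fix a large integer $j$. For large $n$, choose $k$ with $T^js_k\leq n/10<T^{j+1}s_k$. Then $\sigma_kn^{a/2}\in[c_j,C_j]$, where $c_j\to\infty$ as $j\to\infty$.

Place a bounded number of nets from $(B^*)$, with $Ms_k=\lfloor n/10\rfloor$, along the axis of $[0,3n]\times[0,n]^{d-1}$ and somewhat beyond its ends. By Lemma~\ref{l:overlap}, \eqref{eq:gap} and $X\geq X_{k-1}$,
\[
\P[\Cross_n(h-C\sigma_k)]\geq1-C\eps_{T^j,k} .
\]
Letting $n\to\infty$ and then $j\to\infty$, we see that $p^-(\lambda)\to1$ as $\lambda\to-\infty$. For fixed $j$, the box is covered by a bounded number of blocks of side $s_k$. So Lemma~\ref{l:patch}(b) gives $p^-(\lambda)>0$ for every $\lambda$.

Next, let $R$ be the maximum of $(X-X_{k-1})/\sigma_k$ on $B(2n+1)$. It is independent of $X_{k-1}$. By \eqref{eq:blocksum}, it is stochastically dominated by $\sum_{i\geq0}\vartheta^iZ_i'$, where the $Z_i'$ are i.i.d.\ Gamma variables whose shape depends only on $j$. This sum is almost surely finite, and takes arbitrarily small values with positive probability. By \eqref{eq:gap}, $h\geq h_k+3w_k+\kappa\sigma_k$. So $(A^*)$ with $Ms_k=n$ gives
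\[
1-\P[\Ann_n(h+\lambda n^{-a/2})]\geq(1-\eps_{T^j,k})\,\P\big[R\leq\kappa+\lambda/(\sigma_kn^{a/2})\big].
\]
Given $\lambda$, take $j$ with $|\lambda|/c_j\leq\kappa/2$; this shows that $p^+(\lambda)<1$. Letting $\lambda\to\infty$ and then $j\to\infty$ shows that $p^+(\lambda)\to0$.

Finally, let $\eps<\min(p^-(1),1-p^+(-1))$ and let $u$ be close to $h$. By monotonicity in $u$, the integer $n=\lfloor|u-h|^{-2/a}\rfloor$ satisfies both conditions in the definition of $\xi_\eps(u)$. If $\lambda=\lambda(\eps)$ is large, no $n\geq(\lambda/|u-h|)^{2/a}$ satisfies both.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
\emph{The one-arm probability.} The lower bound on $\pi(n)$ follows from $p^-(0)>0$ and a union bound.

For the upper bound, let $m$ be large and $L=s_{\lceil m/2\rceil}$. Then $s_m\leq L^2$ and $L^{-1/40}\leq w_m$. For $\lceil m/2\rceil<k\leq m$, let $E_k$ be the event that $\{U^L+\Psi_{k-1}\geq h_k+2w_k\}$ connects $B(s_k)$ to $B(2s_k)^c$. By $(A_k)$ and Proposition~\ref{prop:fr}, $\P[E_k]\leq1/2$. The event $E_k$ involves only layers $j<k$, and only variables located between distances $s_k/2$ and $3s_k$ from the origin. The variable $Z_j$ involves only layer $j$ in $B(6s_j)$. So the $E_k$ are independent of each other and of the sequence $(Z_j)$.

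Let $R_k=\sum_{j\geq k}\vartheta^{j-k}Z_j$, so that $X\leq X_{k-1}+\sigma_kR_k$ on $B(4s_k)$. Couple $U$ and $U^L$ by Proposition~\ref{prop:fr}. If the coupling succeeds and $R_k\leq\kappa$, then by \eqref{eq:gap} a crossing of the $k$th annulus in $\{X\geq h\}$ implies $E_k$. Hence
\begin{equation}\label{eq:arm}
\pi(2s_m+1)\leq1/L+\E\,2^{-\mathcal N},\qquad\mathcal N=\#\{k:~\lceil m/2\rceil<k\leq m,~R_k\leq\kappa\}.
\end{equation}
The $Z_j$ have exponential moments, so $\sum_{k\leq m}R_k\leq C_1m$ outside an event of probability $e^{-cm}$. Choose $J$ with $12C_1J\vartheta^J\leq\kappa/2$. Outside that event, at least half of the indices $k=m-iJ$, $0\leq i<\lfloor m/(3J)\rfloor$, satisfy $R_k\leq12C_1J$. Reveal the layers in decreasing order. At each such index, the next $J$ layers satisfy $Z_{k-1}+\dots+Z_{k-J}\leq\kappa/2$ with a fixed positive conditional probability, and then $R_{k-J}\leq\kappa$. So $\mathcal N\geq cm$ outside an event of probability $Ce^{-cm}$. Now \eqref{eq:arm} gives $\pi(n)\leq Cn^{-c}$, and in particular $\theta(h)=0$.

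\emph{The scaling relation.} Let $u<h$ be close to $h$, and $n=\lfloor(h-u)^{-2/a}\rfloor$. Take $k$ with $s_k\asymp n$, so that $h-u\leq C\sigma_k$. By Lemma~\ref{l:patch}(b), the probability that $\cV^{u,\Psi}$ connects $0$ to the boundary of $B(n)$ is at most $C\pi(n)$. So $\theta(u)\leq C\pi(n)$.

For the converse, fix a large integer $M_*\geq\max(M_0,4T^2)$, and let $k_0$ be maximal with $\sqrt{M_*}\,s_{k_0}\leq n$. For $k\geq k_0$, take the net $\cG_k$ from $(B^*)$ with $M=M_k:=M_*+k-k_0$, and put $N_k=M_ks_k$. We may assume that $\sum_k\eps_{M_k,k}\leq1/10$. Add the function $(h-h_k+2w_k)\one_{B(4N_k)}$ to the $k$th patch. The resulting patch $\Xi_k$ has cost $C_2\sigma_k$ in $B(5N_k)$, and $\cG_k\subset\{X+\Xi_k\geq h\}$.

The event that the fields are good for all these nets is increasing, and has probability at least $1/2$. By FKG, with probability at least $\pi(n)/2$ it occurs together with a path in $\{X\geq h\}$ from $0$ to the boundary of $B(n)$. Condition on the fields. With probability at least $1/2$, the net $\cG_{k_0}$ meets this path, every $\cG_k$ meets two opposite faces of $B(N_k)$, and every $\cG_{k+1}$ meets $\cG_k$. Here we used that $\cG_k\subset B(3N_{k+1})$ and $2N_k\geq\sqrt{M_{k+1}}\,s_{k+1}$. Apply the domination of patches to finitely many scales, and let their number tend to infinity. We obtain
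\[
\P\Big[0\text{ is in an infinite component of }\Big\{X+C_2\sum_{k\geq k_0}\sigma_k\one_{B(5N_k)}\geq h\Big\}\Big]\geq\pi(n)/4 .
\]
Since $\sigma_{k_0}\asymp h-u$, there is $k_1\leq k_0+C$ with $C_2\sum_{k\geq k_1}\sigma_k\leq h-u$. The terms with $k<k_1$ add up to at most $C\sigma_{k_0}\one_{B(Cs_{k_0})}$, and Lemma~\ref{l:patch}(b) removes them at the price of a constant factor. Hence $\theta(u)\geq c\pi(n)>0$. This proves \eqref{eq:kesten} and shows that $u_c=h$, which completes the proofs of both theorems.
\end{proof}

\end{document}
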